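\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\fA}{{\mathfrak A}}
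\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\uEnd}{\operatorname{\underline{End}}}
\newcommand{\uHom}{\operatorname{\underline{Hom}}}
\newcommand{\ot}{\otimes}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
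\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\sub}{\subset}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\dar}{\dashrightarrow}

\title[Cyclic base change]{Cyclic base change for Hecke operators on the moduli of vector bundles on a curve over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve of genus $\ge 2$ over a local field of characteristic zero, and let $C'\to C$ be a cyclic \'etale covering, for instance the one given by a cyclic extension of the ground field. We prove base change from $C$ to $C'$ in the analytic Langlands correspondence for $\GL_n$. The naive form of this statement is false in general: the half-densities associated with $C$ have to be twisted by the character of $SK_1$ which class field theory attaches to the covering. We show that the multiplicity of an eigenvalue of the twisted Hecke operators is equal to the trace of a generator of the Galois group on the corresponding eigenspace for $C'$.
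\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a local field $F$ of characteristic zero, and let $n\ge 2$.

Every closed point $x\in C$ gives Hecke operators $H_{x,k}$, $1\le k\le n$, acting on half-densities on the moduli space of rank $n$ bundles on $C$. The main problem of the {\it analytic Langlands correspondence} is to describe their joint spectrum (see \cite{Ko,EFK1,BK}). For $F=\C$ the expected answer is given by real opers, and \cite{EFK3} discusses the corresponding form of Langlands functoriality. For non-archimedean $F$ one hopes for an answer in Galois terms, but finding its formulation is posed in \cite[Sec.\ 1.2]{BK} as an open problem. One consequence of such an answer can be stated without knowing it: restriction of Galois parameters should give a {\it base change} of Hecke eigenvalues. In this paper we establish cyclic base change for all $n$ and all $F$ as above, with no condition on the residue characteristic or on the reduction of $C$.

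Let $\pi:C'\to C$ be a connected Galois \'etale covering whose group is cyclic of order $\ell$, with a generator $\si$. We allow $C'=C\ot_F F'$, where $F'/F$ is a cyclic extension. Let $S$ be the set of closed points of $C$ that split completely in $C'$; its preimage is dense in the space of closed points of $C'$. One might expect that for every eigenvalue $\beta(x,k)$ on $C$, the function $\beta(\pi(x'),k)$, where $\pi(x')\in S$, is an eigenvalue on $C'$. We prove that this is true if and only if all closed points of $C$ split (Corollary \ref{naive-cor}).

The correct statement involves a metaplectic twist. Let $\chi\in H^1(C,\Z/\ell)$ be the class of the covering, and let $\OO_S$ be the ring of rational functions that are regular outside $S$. The reciprocity law of Bloch and Saito \cite{Bl,Sa} turns $\chi$ into a character of $SK_1(\OO_S)$, an analog of the Kubota symbol \cite{Ku,BMS}. This character defines a unitary local system of rank one on the set of bundles over $F$. The Hecke operators at the points of $S$ act on half-densities with values in this local system. Let $\EE_\beta(C,\chi)$ be their joint eigenspace with the eigenvalue $\beta$, and let $\EE_{\beta\circ\pi}(C')$ be the corresponding eigenspace of the usual Hecke operators for $C'$. Our main result, Theorem \ref{main-thm}, is the formula
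$$\dim\EE_\beta(C,\chi)=\tr\bigl(\si\,|\,\EE_{\beta\circ\pi}(C')\bigr).$$
Thus, every twisted eigenvalue lifts to $C'$, and every $\si$-invariant eigenvalue of multiplicity one descends to $C$. We do not prove that the spectrum for $C'$ is simple; granting this, base change is a bijection onto the $\si$-invariant eigenvalues. The twist is trivial for $F=\C$, and also for the coverings of a Mumford curve given by subgroups of its Schottky group.

As in the classical theory \cite{La,AC}, we compare a trace with a $\si$-twisted trace. Both are integrals over moduli spaces of group-valued Higgs bundles (cf.\ \cite{FN}), which are fibered over a space of spectral curves $\Si\sub C\times\PP^1$. The coordinate $y$ on $\PP^1$ defines a cyclic algebra $(\chi,y)\in\Br(\Si)$. For $C'$ this algebra is the obstruction to the existence of rational points in the fiber, while for $C$ it gives the character of $\Pic(\Si)$ that we integrate. Lichtenbaum's duality \cite{Li} matches the two integrals. The idea of exchanging torsors and gerbes in $p$-adic integrals over Hitchin fibers is due to Groechenig, Wyss and Ziegler \cite{GWZ}.

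We also have to show that the traces converge and that the spectrum is discrete. The earlier results of this kind in higher genus concern rank $2$. Braverman, Kazhdan and Polishchuk \cite{BKP} showed that Schwartz half-densities on the stack of bundles give smooth half-densities on the very stable locus. Their square-integrability is studied in \cite{KP}. Polishchuk \cite{Po} proved compactness of the Hecke operators for $\PGL_2$, using the idea of \cite{EFK2} of passing to long products. We prove for any $n$ that averages of long products are Hilbert--Schmidt (Theorem \ref{HS-thm}), and derive from this all the analytic facts we need.

The structure of the paper is the following. In Section \ref{Hecke-sec} we define the twisted Hecke operators. In Section \ref{fixed-sec} we describe the fixed points of Hecke correspondences by spectral curves and compare the volume forms arising for $C$ and for $C'$ (Proposition \ref{vol-prop}). Section \ref{conv-sec} contains the proof of convergence, and Section \ref{spec-sec} the spectral decomposition. In Section \ref{BC-sec} we compare the traces; the main results are in Sec.\ \ref{main-sec}.

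\section{Twisted Hecke operators}\label{Hecke-sec}

\subsection{Conventions}

In this section $X$ is a connected smooth projective curve over $F$, of genus $\ge2$ over $F_X:=H^0(X,\OO)$. Degrees and determinants are taken over $F$, and moduli spaces associated with $X$ are viewed over $F$ by the Weil restriction from $F_X$. We set $\la(\GG)=\det R\Gamma(X,\GG)$ and ignore signs in isomorphisms of such lines. A {\it bundle} is a vector bundle of rank $n$, and {\it stable} means geometrically stable. The canonical bundle of the stack $\Bun$ of bundles has the fiber $\la(\uEnd E)$ at $E$. We denote by $N_e$ the smooth moduli space of stable bundles of degree $e$.

We fix a Haar measure on $F$, so that sections of $|\om_W|$ are measures on $W(F)$ for a smooth variety $W$. Recall that nowhere dense subvarieties have measure zero. For non-archimedean $F$, smooth functions are by definition locally constant.

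Let $U_d=U_d(X)$ be the variety of reduced effective divisors of degree $d$. Closed points of degree $d$ form an open subset of $U_d(F)$, which gives a topology on the set of closed points. The residue field of $x$ is denoted by $F_x$.

\subsection{The local system associated with a cyclic covering}\label{loc-sys-sec}

Let $\chi\in H^1(X,\Z/\ell)$ be the class of a covering $X'\to X$, and let $S$ be the set of closed points $x$ at which the restriction $\chi_x$ vanishes. The points over $S$ are dense among the closed points of $X'$. Indeed, for a finite extension $F_1/F$, almost every point of $X'(F_1)$ has an image in $X$ with the residue field $F_1$, and such an image lies in $S$.

Let $\OO_S\sub F(X)$ be the Dedekind ring (possibly a field) of functions regular outside $S$. We have $K_1(\OO_S)=\OO_S^*\oplus SK_1(\OO_S)$. By the localization sequence, $SK_1(\OO_S)$ is the cokernel of the tame symbol $K_2(F(X))\to\bigoplus_{x\notin S}F_x^*$. We define a character $\kappa$ of $K_1(\OO_S)$, trivial on $\OO_S^*$, by
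$$\kappa\bigl((u_x)_{x\notin S}\bigr)=\exp\Bigl(2\pi i\sum_x\inv_{F_x}(\chi_x,u_x)\Bigr),$$
where $(\chi_x,u_x)\in\Br(F_x)$ is the cyclic algebra. This is well defined. Indeed, for $\xi\in K_2(F(X))$ the class $\chi\cup\xi\in H^3(F(X),\mu_\ell^{\ot2})$ has, up to a common sign, the residues $(\chi_x,\pa_x\xi)$, and the sum of the corestrictions of the residues of any class is zero (see \cite{Sa}, \cite[Prop.\ 2.2]{Ro}).

A {\it modification} $\phi:E\dar E'$ of bundles is an isomorphism of their generic fibers. It is an {\it $S$-modification} if it is an isomorphism outside $S$, i.e., an isomorphism of the corresponding projective $\OO_S$-modules $E_S\to E'_S$. For $E=E'$ it has a class in $K_1(\OO_S)$, so $\kappa(\phi)$ is defined. Let us choose a representative $P$ in each isomorphism class of projective modules, and for $E_S\simeq P$ set
$$\LL(E)=\Isom(P,E_S)\times^{\Aut(P),\kappa}\C .$$
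This is a Hermitian line. An $S$-modification induces an isometry $\LL(\phi):\LL(E)\to\LL(E')$, compatibly with compositions, and $\LL(\phi)=\kappa(\phi)$ for $E=E'$. Up to isomorphism, the functor $\LL$ does not depend on the choices.

\begin{lemma}\label{loc-const-lem}
Let $(\phi_w)$ be a family of modifications parametrized by a smooth variety $W$, and let $w_0\in W(F)$. Assume that it is a composition of families of injective maps of bundles and of their inverses, all of which are $S$-modifications at $w_0$.

\noindent
(i) For $w\in W(F)$ close to $w_0$, $\phi_w$ is an $S$-modification.

\noindent
(ii) If $\phi_w:E\dar E$ for a fixed bundle $E$, then $\kappa(\phi_w)$ is constant near $w_0$.
\end{lemma}

\begin{proof}
(i) It is enough to show that if $(D_w)$ is a family of effective divisors with $D_{w_0}$ supported in $S$, then $D_w$ is supported in $S$ for $w$ close to $w_0$. The scheme parametrizing sections of $X'\to X$ over $D_w$ is \'etale over $W$ and has an $F$-point over $w_0$. Hence, it has $F$-points over a neighborhood of $w_0$.

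\noindent
(ii) We can assume that $\phi_{w_0}=1$. Adding to $E_S$ a complementary module with the identity automorphism, we view $\phi_w$ as a matrix. Its leading principal minors are sections of $\OO(D_w)$, for a family $(D_w)$ as above, and they are equal to $1$ at $w_0$. Applying the argument in (i) to the zero divisors of these sections, we see that the minors are in $\OO_S^*$ for $w$ close to $w_0$. Then $\phi_w$ is a product of two unipotent triangular matrices and a diagonal one, so $\kappa(\phi_w)=1$.
\end{proof}

Given a family of bundles $(E_w)$, for a large effective divisor $Z$ supported in $S$ the inclusion $E_{w_0}(-Z)\to E_{w_0}$ extends to a family of maps $E_{w_0}(-Z)\to E_w$. These trivialize the lines $\LL(E_w)$ near $w_0$. By Lemma \ref{loc-const-lem}, we get a local system on $W(F)$, and the maps $\LL(\phi_w)$ are locally constant.

Let $\BB_e(X,\chi)\sub N_e(F)$ be the open subset of stable bundles $E$ defined over $F$, such that $\Aut(E)=F_X^*$ acts trivially on $\LL(E)$. The latter condition is preserved by $S$-modifications. We set
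$$\HH_e(X,\chi)=L^2\bigl(\BB_e(X,\chi),|\om|^{1/2}\ot\LL\bigr).$$
For $\chi=0$ the set $S$ consists of all closed points, $\LL$ is trivial, and we omit $\chi$ from the notation.

\subsection{Hecke operators}\label{Hecke-def-sec}

A modification has {\it type} $(x,k)$, where $1\le k\le n$, if it gives inclusions $E\sub E'\sub E(x)$ with $\dim_{F_x}E'/E=k$. Its inverse has type $(x,-k)$. More generally, we consider the types $D=\sum_j(x_j,k_j)$ with distinct $x_j$. We identify a reduced divisor $\sum x_j$ with $\sum (x_j,1)$.

The stack $Z_D$ of modifications of type $D$ is smooth over $\Bun$ via both projections. Its tangent complex is $R\Gamma(A_\phi)[1]$, where $A_\phi=\uEnd E\cap\uEnd E'$. At the point $x_j$ the trace form gives a perfect pairing between $\uEnd E/A_\phi$ and $\uEnd E'/A_\phi$, with values in the tangent line $\OO(x_j)/\OO$. This gives the Beilinson--Drinfeld isomorphism (cf.\ \cite[Thm.\ 1.1]{EFK1})
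\begin{equation}\label{BD-eq}
\la(A_\phi)^2\simeq\la(\uEnd E)\ot\la(\uEnd E')\ot\fn_D,\qquad \fn_D=\bigotimes_j\Nm(\om_X|_{x_j})^{|k_j|(n-|k_j|)}.
\end{equation}
It is compatible with inversion. It is also compatible with the composition of $\phi:E\dar E'$ and $\phi':E'\dar E''$ with disjoint supports. Indeed, in this case $A_{\phi'\phi}=A_\phi\cap A_{\phi'}$, $A_\phi+A_{\phi'}=\uEnd E'$, and the pairing for $\phi'\phi$ is the direct sum of the pairings for $\phi$ and $\phi'$.

To trivialize $|\fn_D|$ we fix a basis $(\om_i)$ of $H^0(C,\om_C)$ and use the norms $\max_i|\Nm_{F_x/F}\om_i(v)|$ on the tangent lines. For $X=C'$ we use the pull-backs of the same forms. For $D$ supported in $S$, the Hecke operator $H_D$ from half-densities in degree $e$ to those in degree $e+\sum k_j\deg x_j$ is defined by
$$\lan H_D\varphi,\psi\ran=\int\bigl(\LL(\phi)\varphi(E),\psi(E')\bigr).$$
Here we integrate over the manifold of modifications of type $D$ between stable bundles over $F$, and the integrand is a measure by \eqref{BD-eq}. For $\chi=0$ this makes sense for all nonnegative measurable half-densities, the value $\infty$ being allowed. Then $H_{-D}$ is adjoint to $H_D$, and $H_DH_{D'}=H_{D+D'}$ for disjoint supports. For any $\chi$ the same identities hold whenever the integrals converge absolutely. The operator $H_{x,n}$ is unitary, and $H_{x,k}=H_{x,n}H_{x,k-n}$, where $H_{x,0}=1$.

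A {\it test density} of degree $d$ is a continuous compactly supported density $f$ on the open subset of $U_d(F)$ formed by the divisors supported in $S$. We set $H_f=\int f(D)H_D$.

\section{Fixed points of Hecke correspondences}\label{fixed-sec}

We return to the covering $\pi:C'\to C$ and set $F'=F_{C'}$. Everything below applies also to the trivial covering $C\to C$; we mark the corresponding objects with the superscript $0$. We always assume that $d\ge d_0$, where $d_0$ is a sufficiently large constant depending only on $n$ and $C'$.

\subsection{A geometric expression for the traces}\label{trace-sec}

Let $\MM$ be the stack of diagrams of bundles on $C'$
$$\si^*E\xrightarrow{\ \phi_1\ }E'\xleftarrow{\ \phi_2\ }E,$$
where $\phi_i$ is injective with the degeneration divisor $D_i\in U_d(C')$. Let $\MM_e$ be its part where $\deg E=e$. Let $M_e$ be the variety of such diagrams with $E$ and $E'$ stable and with each $\phi_i$ taken up to a scalar. The bundles $\uHom(\si^*E,E')$ and $\uHom(E,E')$ are then semistable of large slope. Hence, $M_e$ is geometrically an open subset in a product of projective bundles over $N_e\times N_{e+d}$. In particular, it is smooth and geometrically irreducible.

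We need the tangent complex of $\MM$ in a flexible form. Let us call a modification $\phi:E\dar E'$ {\it simple} if it has type $D=D_1-D_2$ with $D_1+D_2$ reduced. Let $Q_\phi$ be the sheaf of rational maps from $E$ to $E'$ that coincides with $\uHom(E,E')$ away from $D_2$, and with $\phi\uHom(E',E)\phi$ away from $D_1$. The deformations of $(E,E',\phi)$ in which $D$ is allowed to move are governed by the complex
$$\TT_\phi=[\uEnd E\oplus\uEnd E'\to Q_\phi],\qquad (a,a')\mapsto a'\phi-\phi a,$$
placed in degrees $0$ and $1$. Its cohomology sheaves are $A_\phi$ and the sum $T_D$ of the tangent lines at the points of $D$. So \eqref{BD-eq} holds for $\TT_\phi$, with $\fn_D$ replaced by $\fm_D=\fn_D\ot(\det T_D)^{-2}$.

A {\it cycle} $m$ is a sequence of simple modifications $\phi_i:E_{i-1}\dar E_i$, $1\le i\le r$, with $E_0=\si^*E_r$. It defines a complex of sheaves on $C$,
$$\cA_m=\pi_*\Bigl[\bigoplus_{i=1}^r\uEnd E_i\to\bigoplus_{i=1}^rQ_{\phi_i}\Bigr],\qquad (a_i)\mapsto(a_i\phi_i-\phi_ia_{i-1}),\quad a_0=\si^*a_r .$$
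The exact sequence $0\to\cA_m\to\bigoplus\pi_*\TT_{\phi_i}\to\bigoplus\pi_*\uEnd E_i\to0$ gives an isomorphism
\begin{equation}\label{s-eq}
s_m:\la(\cA_m)^2\simeq\fm,
\end{equation}
where $\fm$ is the product of the lines $\fm_D$ for all the arrows. Composing two adjacent arrows $\phi,\phi'$ with disjoint supports gives a quasi-isomorphism of these complexes, induced by the map $Q_\phi\oplus Q_{\phi'}\to Q_{\phi'\phi}$, $(q,q')\mapsto\phi'q+q'\phi$. By Sec.\ \ref{Hecke-def-sec}, it is compatible with \eqref{s-eq}.

A point $m$ of $\MM$ is a cycle $(\phi_1,\phi_2^{-1})$, and $R\Gamma(\cA_m)[1]$ is the tangent complex of $\MM$ viewed as the fibered product of two Hecke correspondences over $\Bun\times\Bun$. On the stable locus it is an extension of the tangent bundle of $M_e$ by the complex of scalars
\begin{equation}\label{scalar-eq}
[F'\xrightarrow{1-\si}F'][1],
\end{equation}
whose determinant is canonically trivial. Thus, using \eqref{s-eq} and the norms on $\fn_{D_i}$, we can view a pair of test densities $f_1,f_2$ of degree $d$ as a measure $f_1\ov{f}_2$ on $M_e(F)$.

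We let $\si$ act on $\HH_e(C')$ via the automorphism $E\mapsto\si^*E$ of $N_e$. The operators $H_{f_1}\si$ and $H_{f_2}$ have kernels, given by the integrals over $\phi_1$ and over $\phi_2$, respectively. By Fubini's theorem, the scalar product of these kernels is
\begin{equation}\label{trace-eq}
\lan H_{f_1}\si,H_{f_2}\ran_{HS}=\int_{\{m\in M_e(F)\,:\,E\in\BB_e(C')\}}f_1\ov f_2 .
\end{equation}
Similarly, for the operators on $\HH_e(C,\chi)$ we have
\begin{equation}\label{trace0-eq}
\lan H_{f_1},H_{f_2}\ran_{HS}=\int_{\{m\in M^0_e(F)\,:\,E\in\BB_e(C,\chi)\}}\kappa(\phi_2^{-1}\phi_1)\,f_1\ov f_2 .
\end{equation}
For $f_i\ge0$ formula \eqref{trace-eq} holds with values in $[0,\infty]$. Absolute convergence will be proved in Theorem \ref{HS-thm}.

\subsection{Spectral curves}

Consider a curve $\Si\sub C\times\PP^1$ given by an equation
$$P(y)=a_0+a_1y+\ldots+a_ny^n=0,\qquad a_i\in H^0(C,L),\quad \deg L=d.$$
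We denote by $p:\Si\to C$ the projection and by $\NN$ the normal bundle. We have $H^1(\NN)=0$, since $H^1(\OO(\Si))=H^2(\OO)=0$ on $C\times\PP^1$. We say that $\Si$ is {\it regular} if $a_0a_n\disc(P)$ is a nonzero section with only simple zeros. Such a curve is smooth, and it is geometrically connected, being an ample divisor. Regular curves form a smooth open subset $\RR^0$ of the Hilbert scheme. Let $\RR$ be the variety of triples $b=(\Si,D_1,D_2)$, where $\Si\in\RR^0$ and $D_i\in U_d(C')$ satisfy $\pi_*D_1=\dv a_0$, $\pi_*D_2=\dv a_n$. It is \'etale over $\RR^0$.

For a point $m$ of $\MM$ set $\phi=\phi_2^{-1}\phi_1$ and
$$\ga=\phi\circ\si^*\phi\circ\ldots\circ(\si^{\ell-1})^*\phi:E\dar E.$$
Since $\ga\phi=\phi\,\si^*\ga$, the characteristic polynomial of $\ga$ is defined over $F(C)$. We associate with $m$ the curve $\Si$ given by $P(y)=\Nm(\det\phi_2)\det(y-\ga)$. Equivalently, $P(u^\ell)=\pm\det(u\,\pi_*\phi_2-\pi_*\phi_1)$, which shows that the coefficients of $P$ have no poles. We have $\dv a_0=\pi_*D_1$ and $\dv a_n=\pi_*D_2$. We call $m$ regular if $\Si$ is regular. In this way we get a morphism $\MM^{reg}\to\RR$.

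\begin{lemma}\label{fiber-lem}
Let $b=(\Si,D_1,D_2)$ be a point of $\RR$ over a field $K\supset F$, and let $\Si'=\Si\times_CC'$. The fiber $\MM_b$ has a $K$-point if and only if $y\in K(\Si)^*$ is the norm of a rational function on $\Si'$. In this case $\MM_b$ is a trivial torsor over the Picard stack of $\Si$. The action of a line bundle of degree $j$ changes $\deg E$ by $\ell j$.
\end{lemma}

\begin{proof}
The function $y$ on $\Si$ has one simple zero over each point of $\pi_*D_1$ and one simple pole over each point of $\pi_*D_2$. Let $\Delta$ be the unique lift of $\dv y$ to $\Si'$ lying over $D_1-D_2$.

Consider a point of $\MM_b$. Since $D_1$ and $D_2$ are disjoint, it is determined by $(E,\phi)$. Near each point of $C'$ either $\ga$ or $\ga^{-1}$ is a regular endomorphism of $E$. Hence, $E$ is the push-forward of a line bundle $\FF$ on the smooth curve $\Si'$, with $\ga$ acting as $y$ (see \cite{BNR}). As $\phi$ commutes with $\ga$, it comes from a rational map $\si^*\FF\dar\FF$. The divisor of this map is $\Delta$, and its $\ell$-fold composition is $y$. Conversely, any such rational map gives a point of $\MM_b$. Two such data differ by a line bundle on $\Si'$ with a descent datum, i.e., by a line bundle on $\Si$.

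If a point exists, then trivializing $\FF$ generically we see that $y$ is a norm. Conversely, let $y=\Nm\delta$. The divisor $\Delta-\dv\delta$ has zero push-forward to $\Si$, so its coefficients sum up to zero along each $\si$-orbit. Hence, $\Delta-\dv\delta=\Gamma-\si^*\Gamma$ for some divisor $\Gamma$, and we can take $\FF=\OO(\Gamma)$, with the map given by $\delta$.
\end{proof}

For the trivial covering this description extends to all integral curves $\Si$, with $a_0$ and $a_n$ having reduced divisors. Namely, a line bundle $\FF$ on $\Si$ gives the point of $\MM^0$ with $E=p_*\FF$, $E'=p_*\FF(1)$, and $\phi_1,\phi_2$ given by the homogeneous coordinates on $\PP^1$. One recovers $\FF(1)$ as the cokernel of $y\phi_2-\phi_1$. Thus, such pairs $(\Si,\FF)$ form an open substack $\MM^{0,int}\sub\MM^0$.

\begin{lemma}\label{coh-lem}
For $m\in\MM^{reg}$ or $m\in\MM^{0,int}$, the action of $\OO_\Si$ and the variation of the spectral curve give isomorphisms
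$$\underline{H}^0(\cA_m)\simeq p_*\OO_\Si,\qquad \underline{H}^1(\cA_m)\simeq p_*\NN.$$
Hence, at $m$ the fibered product is transversal, the map to the Hilbert scheme is smooth, and
\begin{equation}\label{split-eq}
\la(\cA_m)\simeq\det H^1(\OO_\Si)^{-1}\ot\det H^0(\NN)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is \'etale local on $C$, so we can assume that the covering is split. For regular $m$, locally all the $2\ell$ arrows, except possibly one, are isomorphisms. For $m\in\MM^{0,int}$ we achieve this by a linear change of $(\phi_1,\phi_2)$. Removing the invertible arrows, we get the complex $\uEnd E\to\uEnd E$, $a\mapsto[a,u]$, for an endomorphism $u$ which is cyclic on every fiber. Its kernel is $\OO[u]$. The differential of the characteristic polynomial identifies its cokernel with the sheaf of polynomials of degree $<n$, i.e., with $p_*\NN$. The remaining assertions follow, since $H^2(C,\cA_m)=H^1(\NN)=0$.
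\end{proof}

\begin{lemma}\label{generic-lem}
(i) A general point of $M_e$ is regular.

\noindent
(ii) For $b$ outside a nowhere dense closed subset of $\RR$, the points with stable $E$ and $E'$ are dense in the fiber of $\MM_e$ over $b$.
\end{lemma}

\begin{proof}
We work over $\ov F$.

\noindent
(i) The value of $a_0a_n\disc(P)$ at $x\in C$ is a polynomial $\Theta$ in the $2\ell$ matrices of $\phi_1,\phi_2$ at the points over $x$. This polynomial is square-free. Indeed, $a_0a_n$ is the product of the $2\ell$ determinants. None of them divides $\disc(P)$, as one sees using diagonal matrices. Where all the matrices are invertible, $\disc(P)$ is, up to a unit, the pull-back of the reduced discriminant on $\GL_n$ by a smooth map. Hence, vanishing of $\Theta$ to order $2$ is a condition of codimension $2$ on the $1$-jets of the matrices. For fixed stable $E,E'$ and $d\ge d_0$, the linear map from $(\phi_1,\phi_2)$ to these $1$-jets is surjective for every $x$. As $\dim C=1$, the assertion follows.

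\noindent
(ii) The image of $\MM_e^{reg}$ lies in the closed subset $\RR_e\sub\RR$ given by the condition $\OO(D_1-D_2)\in(1-\si^*)\Pic^e(C')$. This subset is irreducible. Indeed, the pairs $(D_1,D_2)$ vary in an open subset of a product of projective bundles over $\Pic^d(C')\times(1-\si^*)\Pic^e(C')$. For such pairs $\pi_*D_1\sim\pi_*D_2$, and $\Si$ varies in an open subset of $\G_m\times H^0(L)^{n-1}$. By (i) and Lemma \ref{coh-lem}, the image of the stable regular locus is nonempty and open, so it is dense in $\RR_e$. Finally, the nonempty fibers of $\MM_e^{reg}$ are irreducible by Lemma \ref{fiber-lem}.
\end{proof}

\subsection{Comparison of the volume forms}

By \eqref{split-eq}, for a regular point $m$ we can view $s_m$ as an isomorphism between two lines which depend only on $\Si$. Here we use $\pi$ to identify the tangent lines at the points of $D_i$ and of $\pi_*D_i$.

\begin{prop}\label{vol-prop}
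Let $m\in\MM(\ov F)$ and $m^0\in\MM^0(\ov F)$ have the same regular spectral curve. Then $s_m/s_{m^0}$ is a root of unity.
\end{prop}

\begin{proof}
{\bf Step 1}. Consider the untwisted cycles $(E,\ga:E\dar E)$ on $C'_{\ov F}$ with the spectral curve $\Si'=\Si\times_CC'$. They correspond to line bundles $\FF$ on $\Si'$. We claim that for these cycles the isomorphism \eqref{s-eq}, expressed through the cohomology sheaves, does not depend on $\FF$ up to a sign.

It depends on $\FF$ algebraically, so it is constant on each component of the Picard scheme. Let $z$ be a zero of $y$ on $\Si'$. Then $\ga=\phi'\phi$, where $\phi$ is induced by $\FF\to\FF(z)$, and the supports of $\phi$ and $\phi'$ are disjoint. The cycle $(\phi,\phi')$ can be composed in two ways, which gives the cycles corresponding to $\FF$ and to $\FF(z)$. Both compositions respect \eqref{s-eq} and the identifications of Lemma \ref{coh-lem}. Since every component of $\Si'$ contains a zero of $y$, the claim follows.

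\medskip

\noindent
{\bf Step 2}. The isomorphisms $s_m$, $s_{m^0}$ and \eqref{split-eq} are built from exact sequences of sheaves on $C$ and pairings of skyscraper sheaves. So we can repeat their construction with $\la(\cdot)$ replaced by $\la(\cdot\ot V)$, for any vector bundle $V$ on $C_{\ov F}$. We again get two isomorphisms between the same lines. Let $c(V)\in\ov F^*$ be the square of their ratio. Then $c(V\oplus V')=c(V)c(V')$. Also, $c$ is a regular function on the Jacobian of $C$, so $c(V)=c(\OO)$ for line bundles of degree $0$. Since $\pi_*\OO$ is a sum of $\ell$ such line bundles, we get $c(\pi_*\OO)=c(\OO)^\ell$.

On the other hand, $\la(\GG\ot\pi_*\OO)=\det R\Gamma(C',\pi^*\GG)$. Now $\pi^*\cA_{m^0}$ is the complex of the cycle $\pi^*m^0$ on $C'$, while $\pi^*\cA_m$ is the complex of the untwisted cycle formed by all the translates of $\phi_1$ and $\phi_2^{-1}$ by the powers of $\si$. The latter arrows have disjoint supports and compose to $(E,\ga)$. Thus, $c(\pi_*\OO)=1$ by Step 1, and so $c(\OO)^\ell=1$.
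\end{proof}

\section{Convergence of the traces}\label{conv-sec}

\subsection{Formulation of the result and the first reduction}

\begin{theorem}\label{HS-thm}
Let $(X,\chi)$ be as in Section \ref{Hecke-sec}. For every test density $f$ of sufficiently large degree $d$, the operator $H_f:\HH_e(X,\chi)\to\HH_{e+d}(X,\chi)$ is Hilbert--Schmidt.
\end{theorem}

We can assume that $\chi=0$ and $f\ge0$. Replacing $F$ by $F_X$, we can assume that $X=C$. We have to prove finiteness of \eqref{trace-eq} for the trivial covering. The variety $M^0_e$ maps to the smooth variety
$$\Pi=\{(D_1,D_2)\in U_d\times U_d\ |\ D_1\sim D_2\},$$
and our measure is supported over a compact subset of $\Pi(F)$. Locally on $\Pi$ it is bounded by a multiple of $|s|^{1/2}$, where $s$ is the section of $\om^2_{M^0_e}$ given by \eqref{s-eq}.

Let $\KK$ be a function field over $\ov F$ with a divisorial valuation. In the rest of this section $|\cdot|$ denotes the corresponding absolute value, and $R\sub\KK$ the valuation ring. A derivation $\pa$ of $\KK$ over $\ov F$ is {\it logarithmic} if $|\pa h|\le|h|$ for all $h\in\KK$. Such derivations form a free $R$-module $\La_\KK$ with the basis $t\pa_t,\pa_{u_1},\pa_{u_2},\ldots$, where $t$ is a uniformizer and $(u_i)$ lifts a transcendence basis of the residue field. For a top form $\Omega$ we denote by $\|\Omega\|$ the absolute value of $\Omega$ on this basis, and similarly for powers of top forms (this is the K\"ahler norm of \cite{Te}). It does not change under finite extensions of $\KK$.

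It is enough to prove that $\|s\|<1$ for every divisorial valuation of $\ov F(M_e^0)$ having a center on $\Pi$. Indeed, take a smooth model of $M^0_e$, proper over $\Pi$, on which the divisor of $s$ has normal crossings. Then $s$ has at most simple poles on it, so the measure defined by $s$ is locally finite.

Let us make $s$ explicit over $\ov F$. Locally on $\Pi$ we choose a family of line bundles $L$ with sections $a_0$ and $a_n$ cutting out $D_1$ and $D_2$. We also trivialize $\om_\Pi$ and the vector bundles
$$B=H^0(C,L)^{n-1},\qquad B'=H^0(C,L\ot\om_C)^{n-1}.$$
We write their elements as polynomials $u(y)=\sum_{i=1}^{n-1}u_iy^i$. Then $\Pi\times B$ parametrizes the curves $\Si$ with $P=a_0+a(y)+a_ny^n$, $a\in B$. Let $J$ be the relative Picard scheme of the appropriate degree over the locus of integral curves. By Lemma \ref{generic-lem}(i), we have a dominant generically finite rational map $J\dar M^0_e$.

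By adjunction on $C\times\PP^1$, the space $H^0(\om_\Si)$ is the direct sum of $p^*H^0(\om_C)$ and of the space of forms
$$\eta_v=\frac{v(y)}{yP'(y)},\qquad v\in B'.$$
So our trivializations give a generator $\eta$ of $\det H^0(\om_\Si)$, and a nowhere vanishing top form $\Omega=\nu_\Pi\wedge\nu_B\wedge\eta$ on $J$, where $\nu_\Pi$ and $\nu_B$ are the chosen volume forms.

\begin{lemma}\label{unit-lem}
The pull-back of $s$ to $J$ is equal to $\Omega^2$ times an invertible function on $\Pi$.
\end{lemma}

\begin{proof}
Rescaling of $\phi_1$ gives an \'etale map from $J\times\G_m$ to the quotient of $\MM^{0,int}$ by the scalar automorphisms. Hence, by Lemma \ref{coh-lem}, $s$ is a nowhere vanishing section of $\om_J^2$. The generic fiber of $J$ is proper and connected, so $s/\Omega^2$ is an invertible function on the locus of integral curves in $\Pi\times B$. It remains to see that the complement of this locus has codimension $\ge2$. Away from codimension $2$, a member of a very ample linear system on a surface is smooth or has a single node. This excludes a decomposition $\Si=\Si_1+\Si_2$, since for the bidegrees $(d_i,n_i)$ we have $\Si_1\cdot\Si_2=d_1n_2+d_2n_1\ge\min(d,n)\ge2$.
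\end{proof}

The product of $g_\Si$ copies of $\Si$, where $g_\Si$ is the genus, is generically finite over the Jacobian. Thus, we can pass to a finite extension $\KK$ of $\ov F(J)$ over which there are points $z_j=(x_j,y_j)\in\Si(\KK)$, $1\le j\le g_\Si$, such that
$$\Omega=\pm\,\nu_\Pi\wedge\nu_B\wedge\det(z_j^*\eta_i),$$
where $(\eta_i)$ is a basis of $H^0(\om_\Si)$ with the determinant $\eta$. We also assume that $\KK$ contains all the roots of the polynomials $P(x_j,\cdot)$. Let us fix a divisorial valuation of $\KK$ with a center on our open subset of $\Pi$. We have to prove that $\|\Omega\|<1$.

\subsection{Two estimates}

Let $\La_1\supset\La_2$ be the saturated submodules of $\La_\KK$ consisting of derivations that vanish on $\ov F(\Pi)$ and on $\ov F(\Pi\times B)$, respectively. The map $\pa\mapsto\pa a$ identifies $\La_1/\La_2$ with a lattice $\La\sub B_\KK$. We denote by $\|u\|$ the norm on $B_\KK$ with the unit ball $B_R$. For a $1$-form $\eta'$ on $\Si$ let $|\eta'|$ be the maximum of $|(z_j^*\eta')(\pa')|$ over all $j$ and all $\pa'\in\La_2$. Since $C$ is proper, $|p^*\om|\le1$ for $\om\in H^0(C_{\ov F},\om_C)$.

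\begin{lemma}\label{estimate-lem}
For $u\in\La$ and $\om\in H^0(C_{\ov F},\om_C)$ one has $|\eta_{u\om}|\le\min(1,\|u\|^{1/n})$.
\end{lemma}

\begin{proof}
Let $u=\pa a$ with $\pa\in\La_1$, let $\pa'\in\La_2$, and let $z=(x,y)$ be one of the points $z_j$. We choose an \'etale coordinate on $C$ and a trivialization of $L$ near the reduction of $x\in C(R)$. Consider the derivation
$$\delta=\om(\pa'x)\,\pa-\om(\pa x)\,\pa'\in\La_1.$$
It kills $x$, so applying it to the coefficients of $P=P(x,Y)$ we get the polynomial $w=\om(\pa'x)\,u(x,Y)$. Differentiating the equation $P(y)=0$ we find
$$(z^*\eta_{u\om})(\pa')=\frac{w(y)}{yP'(y)}=-\frac{\delta y}{y}.$$
The absolute value of this is $\le1$. It remains to prove that $|\delta y/y|^n\le\|u\|$; we can assume that $\delta y\ne0$.

Since $a_0$ has simple zeros, $|a_0(x)|<1$ implies that its derivative in $x$ is a unit. As $|\pa'a_0(x)|\le|a_0(x)|$, we always have $|\pa'x|\le|a_0(x)|$. The same holds for $a_n$. Hence, the coefficients of $w$ are bounded by $\|u\|\min(|a_0(x)|,|a_n(x)|)$. Let $y^{(1)},\ldots,y^{(n)}$ be the roots of $P$, and let $0<r<|\delta y|\le|y|$ be different from all $|y^{(i)}-y|$. For the Gauss norm $|\cdot|_r$ on the circle $|Y-y|=r$ we have
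\begin{align*}
|w|_r&\le\|u\|\max\bigl(|a_0(x)|,|a_n(x)y^n|\bigr)\le\|u\|\,|a_n(x)|\prod_i\max(|y|,|y^{(i)}|),\\
|P|_r&=|a_n(x)|\prod_i\max(r,|y^{(i)}-y|)\ge (r/|y|)^n\,|a_n(x)|\prod_i\max(|y|,|y^{(i)}|).
\end{align*}
Now $w/P=-\sum_i\delta y^{(i)}/(Y-y^{(i)})$. The coefficient of $(Y-y)^{-1}$ in its Laurent expansion on our circle is $-\sum\delta y^{(i)}$, summed over the roots with $|y^{(i)}-y|<r$. For these roots $|\delta y^{(i)}-\delta y|<r$, because $\delta$ is logarithmic. Since the residue characteristic is zero, this coefficient has the absolute value $|\delta y|$. Therefore,
$$|\delta y|\le r\,|w/P|_r\le r\,\|u\|\,(|y|/r)^n.$$
It remains to let $r$ tend to $|\delta y|$.
\end{proof}

\begin{lemma}\label{pencil-lem}
Assume $d>(n+1)(2g-2)$. Over any extension of $\ov F$, let $W\sub B$ be a subspace, and let $W'=H^0(\om_C)\cdot W\sub B'$. Then $\codim W'\le(1+\frac1n)\codim W$. If $W\ne0$, then $\dim W'>\dim W$.
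\end{lemma}

\begin{proof}
A base point free pencil in $|\om_C|$ gives a map $C\to\PP^1$. The push-forward of $L^{\oplus(n-1)}$ has the form $\bigoplus\OO(c_j)$, where $c_j\ge n-1$ because $H^1(L\ot\om_C^{-n})=0$. Filtering by partial sums and passing to the associated graded spaces, we reduce to the case of $W\sub H^0(\PP^1,\OO(c))$ and $W'\supset H^0(\OO(1))\cdot W$. If $W=0$, then $\codim W'\le c+2\le(1+\frac1n)(c+1)$. Otherwise $\dim W'\ge\dim W+1$, so $\codim W'\le\codim W$.
\end{proof}

\subsection{Proof of Theorem \ref{HS-thm}}

Choose a basis $e_1,\ldots,e_h$ of $B_R$ such that $\La=\bigoplus Rt_ie_i$, where the numbers $\tau_i=\log|t_i|$ are non-increasing. By Lemma \ref{estimate-lem},
$$\log|\eta_{e_i\om}|\le-q(\tau_i),\qquad\text{where }\ q(\tau)=\max\bigl(\tau,(1-\tfrac1n)\tau\bigr).$$
Let $W_i$ be the span of $e_1,\ldots,e_i$ over the residue field, and let $m_i=\dim H^0(\om_C)\cdot W_i$. By Lemma \ref{pencil-lem}, $m_h=h':=\dim B'$. Hence, $B'_R$ has a basis consisting of elements of the form $e_i\om$, in which $e_i$ appears $m_i-m_{i-1}$ times. Using this basis and the filtration $\La_\KK\supset\La_1\supset\La_2$, we get
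$$\log\|\Omega\|\le\log|\nu_\Pi(\La_\KK/\La_1)|+I,\qquad I=\sum_i\tau_i-\sum_i(m_i-m_{i-1})q(\tau_i).$$
The first term is $\le0$. It is negative if the valuation is nontrivial on $\ov F(\Pi)$, since then one of the local coordinates on $\Pi$ has absolute value $<1$. Let $i(\tau)$ be the number of $i$ with $\tau_i>\tau$. Then
$$I=-\int_0^\infty\bigl(m_{i(\tau)}-i(\tau)\bigr)d\tau-\int_{-\infty}^0\Bigl(h-i(\tau)-(1-\tfrac1n)(h'-m_{i(\tau)})\Bigr)d\tau.$$
By Lemma \ref{pencil-lem}, the first integrand is positive when $i(\tau)>0$, and the second is at least $(h-i(\tau))/n^2$. Thus, $I\le0$, and $I<0$ unless $\La=B_R$.

It remains to consider the case when $\La=B_R$ and the valuation is trivial on $\ov F(\Pi)$. Then we can choose the derivation $t\pa_t$ in $\La_1$. It preserves the absolute value of any element of absolute value $\ne1$. Since $t\pa_ta\in B_R$, we get $a\in B_R$, so the valuation has a center on the affine space $B$ over $\ov F(\Pi)$. If this center is not the generic point, then as before $|\nu_B(\La)|<1$, contrary to $\La=B_R$. Hence, the valuation is trivial on $\ov F(\Pi\times B)$. But the generic fiber of $J$ is smooth and proper, so in this case $\Omega$ has no pole, and again $\|\Omega\|<1$. \qed

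\section{The spectral decomposition}\label{spec-sec}

In this section $(X,\chi)$ is one of the pairs $(C,\chi)$, $(C,0)$, $(C',0)$. We write $\HH_e=\HH_e(X,\chi)$, and we assume $d_0$ to be large enough for Theorem \ref{HS-thm}.

\begin{definition}
For a function $\beta:S\times\{1,\ldots,n\}\to\C$, we denote by $\EE_\beta(X,\chi)$ the space of $\psi=(\psi_e)\in\prod_{e\in\Z}\HH_e$ such that for all $x\in S$ and all $k$,
$$H_{x,k}\psi=\beta(x,k)\psi,\qquad H_{x,-k}\psi=\ov{\beta(x,k)}\psi .$$
We say that $\beta$ is an {\it eigenvalue} if $\EE_\beta(X,\chi)\ne0$.
\end{definition}

\subsection{Push-forwards from smooth charts}

Let $W$ and $T$ be smooth varieties, $W\to\Bun\times T$ a smooth morphism, and $q$ its first component, with values in bundles of degree $e$. Let $\varphi$ be a smooth compactly supported section of $|\om_{W/T}|\ot q^*(|\om_{\Bun}|^{-1/2}\ot\LL)$ on $W(F)$. For $t\in T(F)$ the push-forward $q_*\varphi_t$ is defined by
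$$\lan q_*\varphi_t,\psi\ran=\int_{W_t(F)}(\varphi,q^*\psi),\qquad\psi\in\HH_e,$$
where $\psi$ is extended by zero outside $\BB_e(X,\chi)$. For $\chi=0$ these are push-forwards of the kind studied in \cite{BKP}.

\begin{lemma}\label{push-lem}
These integrals converge absolutely, and $t\mapsto q_*\varphi_t$ is a smooth function with values in $\HH_e$.
\end{lemma}

\begin{proof}
Let $V$ be \'etale over $N_{e-d}$, where $d\ge d_0$, and carry a universal family $(E_v)$. Let $W_0$ be the variety of inclusions $E_v\sub E'$ with the degeneration divisor in $U_d$. The map $q_0:W_0\to\Bun$ given by $E'$ is smooth. A continuous compactly supported section on $W_0(F)$ is bounded in absolute value by a product $f(D)\varphi_0(v)$, whose push-forward for $\chi=0$ is $H_f$ applied to a compactly supported continuous half-density. By Theorem \ref{HS-thm}, $q_{0*}$ is therefore a bounded map to $\HH_e$ from the space of continuous sections with a given compact support.

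Every bundle $E'$ over $F$ comes from an $F$-point of some $W_0$: take a general map to $E'$ from a very negative twist of a stable bundle. So, by a partition of unity, we can assume that $\varphi$ is the push-forward of a smooth compactly supported section on $W\times_{\Bun}W_0$. This variety is smooth over $W_0\times T$. Pushing the section forward to $W_0\times T$, we reduce to the case $W=W_0\times T$, in which the assertion follows from the above bound.
\end{proof}

Applying this to the Hecke correspondence with a moving point, we see that for a smooth compactly supported $\varphi\in\HH_e$, the half-density $H_{x,k}\varphi$ is square-integrable and depends continuously on $x\in S$.

\subsection{Boundedness}

\begin{prop}\label{bounded-prop}
(i) The operators $H_{x,k}$, for $x\in S$ and $|k|\le n$, are bounded on $\bigoplus_e\HH_e$ and commute with each other. They are locally bounded and strongly continuous in $x$.

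\noindent
(ii) For $\chi=0$ the function $\beta^+(x,k)=\|H_{x,k}\|$ is an eigenvalue. Its eigenspace is spanned by a half-density $\psi^+$ that is positive almost everywhere.
\end{prop}

\begin{proof}
Assume first that $\chi=0$. Choose nonnegative test densities $f_j$ of degrees $\ge d_0$, such that every compact subset of every $U_d(F)$, $d\ge d_0$, is contained in a set $\{f_j>0\}$. Set $T=\sum_j\epsilon_jH_{f_j}^*H_{f_j}$, where $\epsilon_j>0$ are small enough for $T$ to be compact on each $\HH_e$. (Tensoring with line bundles, we only have to consider finitely many $e$.) The kernel of $T$ is positive, since any two bundles of degree $e$ embed, with reduced degeneration divisors, into any stable bundle of large degree. By the Perron--Frobenius theorem \cite[Thm.\ XIII.43]{RS}, for $\HH_e\ne0$ the maximal eigenvalue $t_e$ of $T$ on $\HH_e$ is simple and has a positive unit eigenvector $\psi_e^+$.

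Let $H=H_{x,k}$ take degree $e$ to degree $e'$, and let $H^*=H_{x,-k}$. The nonnegative half-density $u=H\psi_e^+$ is nonzero. It is locally integrable, since $\lan u,\varphi\ran=\lan\psi_e^+,H^*\varphi\ran<\infty$ for smooth compactly supported $\varphi\ge0$. As $HT=TH$ on nonnegative half-densities, we have $Tu=t_eu$, so $u>0$. The Schur test gives $t_{e'}\le t_e$, and by symmetry $t_{e'}=t_e$. For $r>0$ the vector $u_r=\min(u,r\psi_{e'}^+)\in\HH_{e'}$ satisfies $Tu_r\le t_{e'}u_r$. Pairing with $\psi_{e'}^+$, we see that this is an equality, so $u_r$ is proportional to $\psi_{e'}^+$. Hence, $H\psi_e^+=c\,\psi_{e'}^+$ for some $c>0$, and similarly $H^*\psi_{e'}^+=c\,\psi_e^+$. By the Schur test, the norm of $H$ on $\HH_e$ is equal to
$$c=\lan\psi_e^+,H^*\varphi\ran/\lan\psi_{e'}^+,\varphi\ran,$$
which is continuous in $x$.

The operators for any $\chi$ are dominated by those for $\chi=0$. So they are locally bounded in $x$, and then strongly continuous by Lemma \ref{push-lem}. They commute for distinct points, hence, by continuity, for all points. This proves (i).

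For $\chi=0$, the operator $H^*H$ commutes with all the Hecke operators, which permute the lines $\C\psi^+_e$ transitively. Hence, $c$ does not depend on $e$, and $\psi^+=(\psi_e^+)$ lies in $\EE_{\beta^+}(X)$. Any element of this space has the same $T$-eigenvalue as $\psi^+$, so it is proportional to $\psi^+$.
\end{proof}

\subsection{Collision of points}

We use the following theorem of Harish-Chandra (see \cite{HC1} in the archimedean case and \cite[Thm.\ 3.1]{HC2} in the non-archimedean case): {\it if all the regular semisimple orbital integrals $O_A(h)$ of $h\in C_c^\infty(\gl_k(F_x))$ vanish, then $h(0)=0$.} Multiplying $h$ by a function of the characteristic polynomial, we see that it is enough to have vanishing for $A$ with small eigenvalues.

Let $x\in S$, and let $t\in F(X)$ be a uniformizer at $x$. A matrix $A\in\gl_k(F_x)$ with small eigenvalues defines a torsion sheaf $\GG_A$ supported near $x$, namely, the space $F_x^k$ with $t$ acting by $A$. For regular semisimple $A$ it is the structure sheaf of a reduced divisor $D_A$, which is supported in $S$. (For a relation between Hecke operators and orbital measures in genus $0$, see \cite{BK2}.)

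\begin{lemma}\label{germ-lem}
Let $1\le k\le n$, let $\varphi\in\HH_e$ be smooth with compact support, and let $\psi\in\HH_{e+k\deg x}$. There exists $h\in C_c^\infty(\gl_k(F_x))$ such that
$$\lan H_{D_A}\varphi,\psi\ran=c(A)\,O_A(h),\qquad\lan H_{x,k}\varphi,\psi\ran=c(0)\,h(0)$$
for all regular semisimple $A$ with small eigenvalues. Here $c(A)>0$ depends only on $n$, $F_x$, $A$, and the norms of $dt$ at the points of the support of $\GG_A$.
\end{lemma}

\begin{proof}
We can assume that $\varphi$ comes from an \'etale chart $V\to N_e$ with a universal family. Let $T$ be the Weil restriction to $F$ of the variety of length $k$ sheaves on $X\ot F_x$ equipped with a basis of sections. Near the sheaves supported at the canonical lift of $x$, the action of $t$ makes it \'etale over the Weil restriction of $\gl_k$. So we can identify the matrices with small eigenvalues with an open subset of $T(F)$. Let $W$ be the variety of extensions
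$$0\to E_v\to E'\to\GG_A\to0$$
with $E'$ locally free. The stack of such sequences is smooth over $\Bun\times T$ in two ways, via $E=E_v$ and via $E'$, with the relative tangent spaces $\Ext^1(\GG_A,E)$ and $\Hom(E',\GG_A)$. The form $dt$ identifies the first space with $\Hom(E,\GG_A)^*$. Hence, the product of the two determinants is
$$\det R\Hom(\GG_A,\GG_A)=\det[\gl_k(F_x)\xrightarrow{\operatorname{ad}A}\gl_k(F_x)],$$
which is canonically trivial. Thus, as in Sec.\ \ref{Hecke-def-sec}, $(\LL(\phi)\varphi(E),\psi(E'))$ is a relative measure on $W$ over $T$. It is invariant under the free action of $\GL_k(F_x)$ by changes of basis.

The quotient by this action is open in the space of inclusions $E_v\sub E'$ of the given colength, which is proper over $V(F)$. So we can choose a smooth compactly supported function $\varrho$ on $W(F)$, which has integral $1$ on every orbit for which $v$ is in the support of $\varphi$ and $A$ has small enough eigenvalues. Let $h(A)$ be the integral of $\varrho$ against our measure over $W_A(F)$. By Lemma \ref{push-lem}, $h\in C_c^\infty(\gl_k(F_x))$.

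If $A$ is regular semisimple (resp., $A=0$), then $W_A$ is a torsor under the centralizer of $A$ over the Hecke correspondence of type $D_A$ (resp., $(x,k)$). The above trivialization and \eqref{BD-eq} differ by a Haar measure on the centralizer. Both are defined in terms of the restriction of the sequence $E\to E'\to\GG_A$ to the formal neighborhood of the support of $\GG_A$, and all such restrictions are isomorphic. So this Haar measure depends only on the data listed in the statement. Now both formulas follow from Fubini's theorem.
\end{proof}

Let us say that $\psi\in\prod_e\HH_e$ is a {\it weak eigenvector} if it satisfies the equations defining $\EE_\beta$ for $k=1$.

\begin{cor}\label{germ-cor}
(i) The operators $H_{x,1}$, $x\in S$, have no common kernel on $\HH_e$.

\noindent
(ii) A nonzero weak eigenvector lies in some $\EE_\beta(X,\chi)$, and $\beta(\cdot,1)$ determines $\beta$.

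\noindent
(iii) Let $\beta$ and $\beta'$ be eigenvalues for $(C,\chi)$ and for $C'$. If the equality $\beta'(x',k)=\beta(\pi(x'),k)$ holds on $\pi^{-1}(S)$ for $k=1$, then it holds for all $k$.
\end{cor}

\begin{proof}
(i) The operators are normal, so a vector $\psi$ in the common kernel is killed by all $H_{D_A}^*$. By Lemma \ref{germ-lem} with $k=n$, it is killed by the unitary operator $H_{x,n}^*$.

\noindent
(ii) Let $\psi,\wt\psi$ be nonzero weak eigenvectors with the same eigenvalue. Then $\lan H_{D_A}\varphi,\psi\ran=\beta(D_A)\lan\varphi,\psi\ran$, where $\beta(D)=\prod_{x\in D}\beta(x,1)$. Let $h$ and $\wt h$ be associated with $(\varphi,\psi)$ and $(\wt\varphi,\wt\psi)$. The orbital integrals of $\lan\wt\varphi,\wt\psi\ran h-\lan\varphi,\psi\ran\wt h$ vanish for $A$ with small eigenvalues, so
$$\lan\wt\varphi,\wt\psi\ran\lan H_{x,k}\varphi,\psi\ran=\lan\varphi,\psi\ran\lan H_{x,k}\wt\varphi,\wt\psi\ran$$
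for all $\varphi,\wt\varphi$. Thus, $\psi$ and $\wt\psi$ are eigenvectors of $H_{x,-k}$ with the same eigenvalue. The same follows for $H_{x,k}=H_{x,-n}^{-1}H_{x,k-n}$. By (i), some $\beta(x_1,1)$ is nonzero, so the norms $\|\psi_e\|$ are periodic in $e$. Summing the scalar products over a period, we see that the eigenvalues of $H_{x,k}$ and $H_{x,-k}$ are conjugate.

\noindent
(iii) We repeat this argument with $\psi$ on $C$ and $\wt\psi$ on $C'$, using the uniformizers $t$ and $\pi^*t$. The constants $c(A)$ are the same for both curves.
\end{proof}

\subsection{Discreteness}

Let $\fA$ be the polynomial $*$-algebra in the variables $h_x,h_x^*$, $x\in S$, graded by $\deg h_x=-\deg h_x^*=\deg x$. It acts on $\bigoplus\HH_e$ by $h_x\mapsto H_{x,1}$, and its degree zero part $\fA_0$ acts on each $\HH_e$. For an effective divisor $D$ let $h_D$ be the corresponding monomial. For a character $\xi$ of $\fA_0$ let $\HH_e[\xi]$ be its eigenspace. The operator $H_f^*H_f$ acts on it by the scalar
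\begin{equation}\label{scalar-f-eq}
\xi(f):=\iint f(D_1)\ov{f(D_2)}\,\xi(h_{D_1}h_{D_2}^*).
\end{equation}

\begin{prop}\label{discrete-prop}
The space $\HH_e$ is the Hilbert sum of the spaces $\HH_e[\xi]$, which are finite-dimensional. The characters $\xi$ that appear for some $e$ are exactly the restrictions to $\fA_0$ of the eigenvalues $\beta$. For each eigenvalue $\beta$, let $r>0$ generate the subgroup of $\Z$ spanned by the degrees of the points with $\beta(x,1)\ne0$. Then for every $j$ the projection
\begin{equation}\label{period-eq}
\EE_\beta(X,\chi)\to\bigoplus_{e=j+1}^{j+r}\HH_e[\xi]
\end{equation}
is an isomorphism.
\end{prop}

\begin{proof}
The operators $H_f^*H_f$, for $f$ of degree $\ge d_0$, are compact and commute with each other and with $\fA_0$. Suppose that all of them kill $\psi$. Then $H_D\psi=0$ for all reduced $D$ of degree $\ge d_0$ supported in $S$. By continuity, $\psi$ is killed by a power of each $H_{x,1}$, and so by the normal operator $H_{x,1}$ itself. Hence, $\psi=0$ by Corollary \ref{germ-cor}(i). This gives the first assertion.

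Let $\xi$ appear. The degrees of monomials $v$ with $\xi(vv^*)\ne0$ form a subgroup $r\Z\ne0$. Take such a monomial $v$ of degree $r$. On $\bigoplus_e\HH_e[\xi]$ it acts as a multiple of a unitary operator shifting the degree by $r$. Every other monomial acts as a multiple (possibly zero) of a power of this shift. So an eigenvector of the shift in $\prod_e\HH_e[\xi]$, with an eigenvalue of absolute value $1$, is a weak eigenvector. It is determined by $r$ consecutive components, which can be arbitrary. Conversely, every weak eigenvector has this form. It remains to apply Corollary \ref{germ-cor}(ii).
\end{proof}

\section{Application to base change}\label{BC-sec}

From now on $\chi\in H^1(C,\Z/\ell)$ is the class of $\pi:C'\to C$, and $S\sub C$ is the set of split points.

\subsection{The Brauer class of a spectral curve}

Let $b=(\Si,D_1,D_2)\in\RR(F)$. The divisors $\pi_*D_i$ are reduced, so they are supported in $S$. Hence, the cyclic algebra $\alpha_b=(p^*\chi,y)\in\Br(F(\Si))$ is unramified, i.e., $\alpha_b\in\Br(\Si)$. It defines a character of $\Pic(\Si)$,
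$$\Bigl\lan\alpha_b,\OO\bigl(\sum n_zz\bigr)\Bigr\ran=\exp\Bigl(2\pi i\sum n_z\inv_{F_z}\alpha_b(z)\Bigr).$$
We use the following fact: {\it a class in $\Br(\Si)$ whose restrictions to all closed points are trivial is trivial.} It is due to Lichtenbaum \cite{Li} for $p$-adic $F$, to Witt \cite{Wi} for $F=\R$, and to Tsen for $F=\C$.

\begin{lemma}\label{Brauer-lem}
(i) The fiber $\MM_b$ has an $F$-point if and only if the character $\lan\alpha_b,\cdot\ran$ is trivial.

\noindent
(ii) For the point of $\MM^0(F)$ given by $\FF\in\Pic(\Si)$ one has $\kappa(\phi_2^{-1}\phi_1)=\lan\alpha_b,\FF\ran$.
\end{lemma}

\begin{proof}
(i) The cyclic algebra $\alpha_b$ is trivial if and only if $y$ is a norm from $\Si'$. So the assertion follows from Lemma \ref{fiber-lem} and the above fact.

\noindent
(ii) The ring of functions on the preimage of $\operatorname{Spec}\OO_S$ in $\Si$ is $A=\OO_S[y]/(P)$, and $y\in A^*$. The automorphism $\phi_2^{-1}\phi_1$ is the multiplication by $y$ on the invertible $A$-module corresponding to $\FF=\OO(\sum n_zz)$. Its class in $K_1(A)$ is the product $[\FF]\cdot[y]$, which is the sum of $[y]$ and of the image of $(y(z)^{n_z})\in\bigoplus_{p(z)\notin S}F_z^*$. Now we apply the transfer to $K_1(\OO_S)$. The first term becomes the class of a companion matrix, which has trivial $SK_1$-component. The second becomes the sum of the classes of $\Nm_{F_z/F_{p(z)}}y(z)^{n_z}$. It remains to use the equality
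$$\inv_{F_{p(z)}}(\chi_{p(z)},\Nm y(z))=\inv_{F_z}\alpha_b(z),$$
and to note that $\alpha_b(z)=0$ for $p(z)\in S$.
\end{proof}

\subsection{Comparison of the traces}

We say that a test density $f$ for $C'$ is {\it split} if it has degree $\ge d_0$ and is supported on divisors $D$ with $\pi_*D$ reduced. The map $D\mapsto\pi_*D$ is \'etale there, so $\pi_*f$ is a test density for $(C,\chi)$.

\begin{theorem}\label{trace-thm}
Let $Z$ be a nonzero effective divisor supported in $S$, and let $m=\ell n\deg Z$. For split test densities $f_1,f_2$ of the same degree one has
$$\sum_{e=1}^m\tr\bigl(H_{f_2}^*H_{f_1}\si\,|\,\HH_e(C')\bigr)=\sum_{e=1}^m\tr\bigl(H_{\pi_*f_2}^*H_{\pi_*f_1}\,|\,\HH_e(C,\chi)\bigr).$$
\end{theorem}

\begin{proof}
By Theorem \ref{HS-thm}, the traces exist and are given by the absolutely convergent integrals \eqref{trace-eq} and \eqref{trace0-eq}. By Lemma \ref{generic-lem}(i), we can integrate over the regular points only.

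\medskip

\noindent
{\bf Step 1}. First we restore the scalars. The isomorphism classes of $F$-points of $\MM$ over a point of the domain of integration in \eqref{trace-eq} form a torsor over $F'^*/(1-\si)F'^*$. By Hilbert's Theorem 90 and local class field theory, the norm identifies this group with an open subgroup $\Gamma\sub F^*$ of index $\ell_0=[F':F]$. An element $c\in\Gamma$ multiplies $\ga$ by $c^{\ell/\ell_0}$. The kernel of \eqref{scalar-eq} is $F$, its cokernel is identified with $F$ by the trace, and these identifications agree with the canonical trivialization of its determinant (over $\ov F$ this is a computation with a cyclic permutation matrix). Hence, the measure that $f_1\ov f_2$ defines on the isomorphism classes in $\MM(F)$ is the product of the measure on $M_e(F)$ and of $d^*c=|dc/c|$.

The group $F^*$ acts on $\RR^0(F)$ by rescaling $y$. Choose a continuous function $\rho>0$ on $\RR^0(F)$ with $\rho(c\Si)=|c|\rho(\Si)$, e.g., the $n$th root of a norm of $a_0/a_n$. For $t>2$ let $w_t$ be the characteristic function of the set $\{t^{-1}\le\rho\le t\}$, divided by the volume of $\{c\in F^*\ |\ t^{-1}\le|c|\le t\}$. As $t\to\infty$, for every character $\theta$ of $F^*$ of finite order we have
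$$\int_\Gamma w_t(c^{\ell/\ell_0}\Si)\,d^*c\to\frac1\ell,\qquad\int_{F^*}w_t(c\Si)\theta(c)\,d^*c\to\begin{cases}1,&\theta=1,\\0,&\theta\ne1,\end{cases}$$
and these integrals are uniformly bounded. We apply the second formula to the character by which the scalars act on $\LL(E)$. By dominated convergence, the two traces in degree $e$ are equal to
\begin{equation}\label{limit-eq}
\ell\cdot\lim_{t\to\infty}\int_{\MM_e(F)}w_t\,f_1\ov f_2\qquad\text{and}\qquad\lim_{t\to\infty}\int_{\MM_e^0(F)}w_t\,\kappa(\phi_2^{-1}\phi_1)\,\pi_*f_1\,\pi_*\ov f_2,
\end{equation}
where we integrate over the isomorphism classes of regular points with stable $E$ and $E'$.

\medskip

\noindent
{\bf Step 2}. Now we integrate along the fibers of the maps to $\RR$ and $\RR^0$. By Lemma \ref{generic-lem}(ii), we can drop the stability condition. By the definition of $\pi_*f_i$, the second integral can also be written as an integral over $\RR(F)$, with $f_i$ in place of $\pi_*f_i$. By \eqref{split-eq} and Proposition \ref{vol-prop}, in both integrals, and for all $e$, the measure is the product of the same measure $\mu$ on $\RR(F)$ and of the same Haar measures on the groups $\Pic(\Si)$.

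Let $v(b)$ be the volume of the compact group $\Pic(\Si)/\Z\cdot p^*Z$. The divisor $p^*Z$ changes the degree $e$ by $m$ on $\MM_b$, and by $m/\ell$ on $\MM^0_\Si$. By Lemmas \ref{fiber-lem} and \ref{Brauer-lem}(i), the part of $\MM_b(F)$ with $1\le e\le m$ has volume $v(b)$ if $\alpha_b=0$, and is empty otherwise. By Lemma \ref{Brauer-lem}(ii), the corresponding integral over the fiber of $\MM^0$ is
$$\int_{\Pic(\Si)/\Z\cdot\ell p^*Z}\lan\alpha_b,\FF\ran\,d\FF=\begin{cases}\ell\, v(b),&\alpha_b=0,\\0,&\alpha_b\ne0.\end{cases}$$
Thus, after summation over $e$, both expressions \eqref{limit-eq} become $\ell\cdot\lim_t\int_{\alpha_b=0}w_t\,v\,\mu$.
\end{proof}

\subsection{Main theorems}\label{main-sec}

For a function $\beta:S\times\{1,\ldots,n\}\to\C$, let $\EE_{\beta\circ\pi}(C')$ be the subspace of $\prod_e\HH_e(C')$ on which $H_{x',k}$ and $H_{x',-k}$ act by $\beta(\pi(x'),k)$ and its conjugate, for all $x'\in\pi^{-1}(S)$. It is preserved by $\si$. Since $\pi^{-1}(S)$ is dense and the Hecke operators are strongly continuous, this space, if nonzero, is an eigenspace of all the Hecke operators for $C'$. Its eigenvalue is the unique continuous extension of $\beta\circ\pi$. Every $\si$-invariant eigenvalue for $C'$ has this form for a unique function $\beta$.

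\begin{theorem}\label{main-thm}
Let $C$ be a smooth projective geometrically connected curve of genus $\ge2$ over a local field of characteristic zero, and let $n\ge2$. Let $\pi:C'\to C$ be a connected cyclic \'etale covering with the class $\chi$ and a generator $\si$ of the Galois group. Then for every $\beta$ the spaces $\EE_\beta(C,\chi)$ and $\EE_{\beta\circ\pi}(C')$ are finite-dimensional, and
$$\dim\EE_\beta(C,\chi)=\tr\bigl(\si\,|\,\EE_{\beta\circ\pi}(C')\bigr).$$
\end{theorem}

\begin{proof}
We can assume that one of the two spaces is nonzero. By Corollary \ref{germ-cor}, both are then the spaces of all weak eigenvectors with the eigenvalue given by $\beta(\cdot,1)$. Let $r$ be defined by $\beta$ as in Proposition \ref{discrete-prop}; by continuity, it is the same for $C$ and for $C'$. We choose $Z$ in Theorem \ref{trace-thm} so that $r$ divides $m$.

Let $\fA'$ be the polynomial $*$-algebra in the variables $h_{x'},h_{x'}^*$, for $x'\in\pi^{-1}(S)$. It acts on $\bigoplus\HH_e(C')$, and it acts on $\bigoplus\HH_e(C,\chi)$ by $h_{x'}\mapsto H_{\pi(x'),1}$. By density of $\pi^{-1}(S)$, in both cases the eigenspaces of $\fA'_0$ are those of Proposition \ref{discrete-prop}. Below we write $H_f$ for $H_{\pi_*f}$ on the side of $C$.

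\medskip

\noindent
{\bf Step 1}. We claim that for a split test density $f$ and any $u\in\fA'_0$,
\begin{equation}\label{u-trace-eq}
\sum_{e=1}^m\tr\bigl(H_f^*H_f\,u\,\si\,|\,\HH_e(C')\bigr)=\sum_{e=1}^m\tr\bigl(H_f^*H_f\,u\,|\,\HH_e(C,\chi)\bigr).
\end{equation}
We can take $u=h_{D_1}h_{D_2}^*$. By Theorem \ref{trace-thm}, it suffices to approximate $h_DH_f$ in the Hilbert--Schmidt norm, simultaneously for both curves, by operators $H_{f_1}$ with $f_1$ split. By Proposition \ref{bounded-prop}, each factor $h_{x'}$ of $h_D$ is a bounded strong limit of averages $H_{g}$, where the densities $g$ concentrate at $x'$. So it is enough to approximate $H_{g_1}\cdots H_{g_j}H_f$. This operator is the integral of the Hecke operators against the convolution $g_1*\ldots*g_j*f$, which is a continuous density on the set of divisors with reduced push-forward. Multiplying the convolution by an increasing sequence of cutoff functions, we get split test densities. The corresponding kernels converge in $L^2$, since they are dominated by the kernel of the untwisted Hilbert--Schmidt operator $H_{|g_1|}\cdots H_{|g_j|}H_{|f|}$.

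\medskip

\noindent
{\bf Step 2}. Let $p_\xi$ be the orthogonal projector onto the eigenspace of a character $\xi$ of $\fA'_0$. By \eqref{scalar-f-eq}, the identity \eqref{u-trace-eq} can be written as an absolutely convergent sum
$$\sum_\xi\xi(u)\,\xi(f)\sum_{e=1}^m\Bigl(\tr\bigl(p_\xi\si\,|\,\HH_e(C')\bigr)-\dim\HH_e(C,\chi)[\xi]\Bigr)=0.$$
All the characters here lie in the compact spectrum of the $C^*$-algebra generated by $\fA_0'$ on the direct sum of our Hilbert spaces. By the Stone--Weierstrass theorem, the coefficient of each $\xi(u)$ vanishes.

Now let $\xi$ be the character defined by $\beta\circ\pi$. The continuous function $\beta(\pi(\cdot),1)$ is nonzero on some nonempty open set. Choose a divisor $D$ of degree $\ge d_0$ supported in this set, with $\pi_*D$ reduced. For $f\ge0$ concentrated near $D$ we have $\xi(f)\ne0$. Hence,
$$\sum_{e=1}^m\tr\bigl(\si\,|\,\HH_e(C')[\xi]\bigr)=\sum_{e=1}^m\dim\HH_e(C,\chi)[\xi].$$
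For $C'$ the isomorphisms \eqref{period-eq} commute with $\si$. So the two sides are equal to $\frac mr\tr(\si\,|\,\EE_{\beta\circ\pi}(C'))$ and $\frac mr\dim\EE_\beta(C,\chi)$.
\end{proof}

\begin{cor}\label{lift-cor}
(i) If $\beta$ is an eigenvalue for $(C,\chi)$, then $\beta\circ\pi$ extends to an eigenvalue for $C'$, of at least the same multiplicity.

\noindent
(ii) A $\si$-invariant eigenvalue for $C'$ of multiplicity one comes from a unique eigenvalue for $(C,\chi)$, which has multiplicity one. In this case $\si$ fixes the eigenvector.

\noindent
(iii) For $x'\in\pi^{-1}(S)$, the norm of $H_{x',k}$ is equal to the norm of $H_{\pi(x'),k}$ on $\bigoplus\HH_e(C,\chi)$.
\end{cor}

\begin{proof}
Part (i) is clear. In (ii) the trace of $\si$ is both a root of unity and a nonnegative integer. By Proposition \ref{discrete-prop}, the norms in (iii) are the suprema of the absolute values of the eigenvalues. So (iii) follows from (i), together with (ii) applied to the eigenvalue $\beta^+$ for $C'$ (see Proposition \ref{bounded-prop}(ii)).
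\end{proof}

Finally, we show that the twist cannot be avoided.

\begin{cor}\label{naive-cor}
The following conditions are equivalent:

\noindent
(a) for every eigenvalue $\beta$ of the untwisted Hecke operators for $C$, there is an eigenvalue for $C'$ which agrees with $\beta\circ\pi$ on $\pi^{-1}(S)$;

\noindent
(b) every closed point of $C$ splits completely in $C'$.
\end{cor}

\begin{proof}
If (b) holds, then $\LL$ is trivial, so (a) follows from Corollary \ref{lift-cor}(i).

Assume that (a) holds for the eigenvalue $\beta^+$ of $C$. The twisted operators are dominated by the untwisted ones, so Corollary \ref{lift-cor}(iii) shows that $\|H_{x',k}\|=\beta^+(\pi(x'),k)$ on $\pi^{-1}(S)$. By Corollary \ref{lift-cor}(ii), there exists a nonzero $\psi\in\EE_{\beta^+}(C,\chi)$. For a test density $f\ge0$ for $(C,\chi)$, the eigenvalue $\beta^+(f)$ of $H_f$ satisfies
$$\beta^+(f)|\psi|=|H_f\psi|\le H_f|\psi|,$$
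where the last operator is untwisted. Pairing with $\psi_e^+$, we see that this is an equality. Hence, for almost all injective $S$-modifications $\phi:E\to E'$ of degree $\ge d_0$ with $\psi(E)\ne0$, the vector $\LL(\phi)\psi(E)$ has the same phase as $\psi(E')$. It follows that $\kappa(\phi_2^{-1}\phi_1)=1$ for almost all pairs of such modifications $\phi_1,\phi_2:E\to E'$.

Now suppose that some point $x$ does not split. By local class field theory, $\kappa$ is nontrivial on $F_x^*$, and so on $K_1(\OO_S)$. Let $E_0$ be in the essential support of $\psi$. For a projective module of rank $\ge2$ over a Dedekind ring, the automorphism group surjects onto $K_1$ (see \cite[Ch.\ IV, \S3]{Ba}). So there is an $S$-modification $\ga:E_0\dar E_0$ with $\kappa(\ga)\ne1$. We can write $\ga=\phi_2^{-1}\phi_1$, with $\phi_1,\phi_2:E_0\to E_0(Z)$ for a large divisor $Z$ supported in $S$. By Lemma \ref{loc-const-lem}, we have $\kappa(\phi_2^{-1}\phi_1)\ne1$ for all nearby $(E,E',\phi_1,\phi_2)$. Those with reduced degeneration divisors and $\psi(E)\ne0$ form a set of positive measure, which is a contradiction.
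\end{proof}

\begin{thebibliography}{EFK3}

\bibitem[AC]{AC} J.~Arthur, L.~Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, Princeton, 1989.

\bibitem[Ba]{Ba} H.~Bass, {\it Algebraic $K$-theory}, Benjamin, New York, 1968.

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, {\it Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IHES 33 (1967).

\bibitem[BNR]{BNR} A.~Beauville, M.~S.~Narasimhan, S.~Ramanan, {\it Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem[Bl]{Bl} S.~Bloch, {\it Algebraic $K$-theory and classfield theory for arithmetic surfaces}, Ann. of Math. 114 (1981).

\bibitem[BK1]{BK} A.~Braverman, D.~Kazhdan, {\it Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, arXiv:2112.08139.

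\bibitem[BK2]{BK2} A.~Braverman, D.~Kazhdan, {\it Square-integrable representations and Hecke eigenvalues over a local non-archimedean field}, arXiv:2610.17317.

\bibitem[BKP]{BKP} A.~Braverman, D.~Kazhdan, A.~Polishchuk, {\it Schwartz $\kappa$-densities for the moduli stack of rank $2$ bundles on a curve over a local field}, arXiv:2401.01037.

\bibitem[EFK1]{EFK1} P.~Etingof, E.~Frenkel, D.~Kazhdan, {\it Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).

\bibitem[EFK2]{EFK2} P.~Etingof, E.~Frenkel, D.~Kazhdan, {\it Analytic Langlands correspondence for $PGL_2$ on $\PP^1$ with parabolic structures over local fields}, Geom. Funct. Anal. 32 (2022).

\bibitem[EFK3]{EFK3} P.~Etingof, E.~Frenkel, D.~Kazhdan, {\it A general framework for the analytic Langlands correspondence}, arXiv:2311.03743.

\bibitem[FN]{FN} E.~Frenkel, B.~C.~Ng\^o, {\it Geometrization of trace formulas}, Bull. Math. Sci. 1 (2011).

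\bibitem[GWZ]{GWZ} M.~Groechenig, D.~Wyss, P.~Ziegler, {\it Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. 221 (2020).

\bibitem[HC1]{HC1} Harish-Chandra, {\it Some results on an invariant integral on a semisimple Lie algebra}, Ann. of Math. 80 (1964).

\bibitem[HC2]{HC2} Harish-Chandra, {\it Admissible invariant distributions on reductive $p$-adic groups}, University Lecture Series 16, AMS, 1999.

\bibitem[KP]{KP} D.~Kazhdan, A.~Polishchuk, {\it $L^2$-property for algebraic stacks over local non-archimedean fields}, arXiv:2601.14557.

\bibitem[Ko]{Ko} M.~Kontsevich, {\it Notes on motives in finite characteristic}, in {\it Algebra, arithmetic, and geometry}, Vol. II, Birkh\"auser, 2009.

\bibitem[Ku]{Ku} T.~Kubota, {\it Ein arithmetischer Satz \"uber eine Matrizengruppe}, J. Reine Angew. Math. 222 (1966).

\bibitem[La]{La} R.~P.~Langlands, {\it Base change for $GL(2)$}, Ann. of Math. Studies 96, Princeton, 1980.

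\bibitem[Li]{Li} S.~Lichtenbaum, {\it Duality theorems for curves over $p$-adic fields}, Invent. Math. 7 (1969).

\bibitem[Po]{Po} A.~Polishchuk, {\it Compactness of Hecke operators for $PGL_2$-bundles over local fields}, arXiv:2612.36478.

\bibitem[RS]{RS} M.~Reed, B.~Simon, {\it Methods of modern mathematical physics IV}, Academic Press, 1978.

\bibitem[Ro]{Ro} M.~Rost, {\it Chow groups with coefficients}, Doc. Math. 1 (1996).

\bibitem[Sa]{Sa} S.~Saito, {\it Class field theory for curves over local fields}, J. Number Theory 21 (1985).

\bibitem[Te]{Te} M.~Temkin, {\it Metrization of differential pluriforms on Berkovich analytic spaces}, in {\it Nonarchimedean and tropical geometry}, Springer, 2016.

\bibitem[Wi]{Wi} E.~Witt, {\it Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper}, J. Reine Angew. Math. 171 (1934).

\end{thebibliography}

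\end{document}
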